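\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

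\title[Birational boundedness of log Calabi--Yau threefolds]{Birational boundedness of log Calabi--Yau threefolds with maximal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth three-dimensional log Calabi--Yau pairs with maximal boundary and bounded third Betti number form finitely many algebraic families, up to volume preserving birational maps. This is a substitute in dimension three for the theorem that every Looijenga pair has a toric model. The bound on the Betti number cannot be dropped. As an application, the components of projective Kulikov degenerations of Calabi--Yau threefolds with Hodge--Tate limit belong to finitely many birational families, which do not depend on the threefold.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. By a \emph{log Calabi--Yau pair} $(Y,D)$ we mean a smooth projective variety $Y$ and a reduced simple normal crossings divisor $D\in|-K_Y|$. The pair carries a volume form $\Omega$ with $\dv(\Omega)=-D$, unique up to a scalar. It has \emph{maximal boundary} if some stratum of $D$ is a point. A birational map of pairs is \emph{volume preserving} if it identifies the volume forms. We use the term \emph{toric model} in the wide sense of a volume preserving birational map to a toric pair.

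Every log Calabi--Yau surface with maximal boundary has a toric model \cite[Proposition 1.3]{GHK1}. In other words, all these surfaces lie in a single volume preserving birational class. The Torelli theorem of Gross--Hacking--Keel \cite{GHK2} rests on this fact, and so does their mirror construction. In dimension three, Lutz \cite{Lutz} proved a generic Torelli theorem for blowups of toric pairs with $H^3(Y)=0$. He points out that the more natural class would be that of all pairs with maximal boundary. The obstacle is that such pairs need not have a toric model, or even be rational \cite{Kal}. One is thus led to ask which birational classes must be added to the toric one.

We show that the answer is controlled by $H^3(Y)$.

\begin{theorem}\label{thm:main}
For every integer $n$ there is an integer $N$ with the following property. Let $(Y,D)$ be a three-dimensional log Calabi--Yau pair with maximal boundary and $b_3(Y)\le n$. Then there is a birational map from $Y$ to a hypersurface $\{F=0\}\subset\mathbb A^4$ which identifies $\Omega$ with
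\[
\frac{P}{Q}\,dx_1\wedge dx_2\wedge dx_3,
\]
where $F$, $P$ and $Q$ are polynomials of degree at most $N$.
\end{theorem}

Equivalently, these pairs form finitely many algebraic families up to volume preserving birational maps. In particular, this holds for all pairs with maximal boundary and $H^3(Y,\QQ)=0$.

The theorem assumes nothing about the rationality of $Y$, its Picard rank, or the combinatorics of $D$. The pairs themselves are not bounded, since blowing up points on the double curves of $D$ adds arbitrarily many moduli without changing $b_3$. The hypothesis on $b_3$ is needed: without it, even the varieties $Y$ are not birationally bounded (Proposition~\ref{prop:sharp}).

Pairs with maximal boundary are the pieces into which a Calabi--Yau threefold breaks at a large complex structure limit. This gives the following application.

\begin{corollary}\label{cor:main}
Let $\cX$ be a projective semistable degeneration of threefolds over a disc, with $K_{\cX}\sim0$, such that four components of the central fiber have a common point. Suppose that
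\[
\dim\mathrm{Gr}^W_3H^3_{\lim}\le n .
\]
Then every component of the central fiber, with its double locus as boundary, satisfies the conclusion of Theorem~\ref{thm:main}. In particular, a single constant $N$ works for all such degenerations whose limit mixed Hodge structure is of Hodge--Tate type.
\end{corollary}

\subsection{Relation to earlier work}
Birational boundedness is known for large classes of \emph{klt} log Calabi--Yau pairs, by Chen--Di Cerbo--Han--Jiang--Svaldi \cite{CDHJS}, Birkar--Di Cerbo--Svaldi \cite{BDS} and Han--Jiang \cite{HJ}. Those results need a positive lower bound on log discrepancies, and Proposition~\ref{prop:sharp} shows that they do not extend to reduced boundaries. For maximal boundaries, Ducat \cite{Ducat} constructed toric models of all pairs $(\PP^3,D)$, and Loginov--Moraga--Vasilkov \cite{LMV} studied toric models of smooth Fano threefolds. These works start from a bounded family of varieties. We know of no earlier finiteness statement for arbitrary threefolds with maximal boundary.

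We do not prove the Torelli conjecture of \cite{Lutz} for pairs without a toric model. Theorem~\ref{thm:main} is a structure theorem for that class: for $H^3(Y)=0$, it confines the pairs without a toric model to finitely many birational families. We do not list these families or compute $N$.

\subsection{Outline}
The minimal model program turns $Y$ into a Fano threefold, a del Pezzo fibration or a conic bundle. Fano threefolds are bounded, so the work lies in the two other cases. In Section 2 we show that the fibration can be realized on a \emph{smooth} log Calabi--Yau model with the same third Betti number.

In Section 3 we treat del Pezzo fibrations. Up to finite ambiguity, the generic fiber is determined by its periods, which are algebraic functions on the base. The main point is Proposition~\ref{prop:height}. It says that a period can become trivial only at one of at most $b_3(Y)+29$ points of the base, and only to order at most $4$. This bounds the degrees of the periods. The proof uses both the smoothness and the projectivity of $Y$.

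In Section 4 we treat conic bundles. We find a model of the base which is still log Calabi--Yau and on which the discriminant is a nodal curve of bounded genus. Either the base and the discriminant are then bounded, or we are reduced to Section 3. Section 5 contains the proofs of the theorem and the corollary, and the example showing that $b_3$ must be bounded.

\section{Preliminaries}

\subsection{Log Calabi--Yau threefolds}
From now on $(Y,D)$ is a log Calabi--Yau threefold with maximal boundary and $b_3(Y)\le n$. A quantity is \emph{bounded} if it is bounded in terms of $n$.

The divisor $D$ is connected. Each component $D_v$ is a rational surface, and the double curves on it form an anticanonical cycle $\partial D_v$ of smooth rational curves (see \cite{KX} and \cite[Section 2.4]{Lutz}).

The \emph{log discrepancy} of a prime divisor $G$ over $Y$ is $A(G)=1+\ord_G\Omega$. It is always nonnegative, and it is $0$ or $1$ if $G$ lies on $Y$. We use the same terminology for log forms on surfaces.

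\begin{definition}
A \emph{modification} of $(Y,D)$ is a finite sequence of the following operations:
\begin{itemize}
\item blowing up a stratum of $D$;
\item blowing up a point of a double curve which is not a triple point;
\item blowing up a smooth rational curve in $D$ which is disjoint from the double curves;
\item flopping an extremal ray whose curves are disjoint from $D$.
\end{itemize}
\end{definition}

The result is again a log Calabi--Yau pair with maximal boundary, with the same form $\Omega$ and the same $b_3$. For flops, the preservation of smoothness and of Betti numbers is due to Koll\'ar \cite{Kol89}.

\subsection{Bounded sets of volume forms}
\begin{definition}
A set of threefolds with nonzero rational $3$-forms is \emph{birationally bounded} if there is a family of threefolds with a relative rational $3$-form, over a base of finite type, such that each member of the set is birational to a fiber, compatibly with the forms.
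\end{definition}

By the primitive element theorem and Noetherian induction, this is equivalent to a bound on degrees as in Theorem~\ref{thm:main}. We freely stratify the base of a family and pass to finite covers of it.

Let $K=\CC(s)$. The \emph{degree} of an element of a finite extension $L$ of $K$ is its degree as a rational function on the curve with function field $L$.

\begin{lemma}\label{lem:descent}
Let $\cM$ be an algebraic space of finite type and $c\colon\cM\to\mathbb A^m$ a quasi-finite morphism. Let $\cS\to\cM$ be a family of surfaces with a relative rational $2$-form $\omega$, and let $G$ be a finite group acting on the family and preserving $\omega$. Consider
\begin{itemize}
\item Galois extensions $L/K$ with group $G'\subset G$, branched over a bounded number of points;
\item $G'$-equivariant points $\mu\in\cM(L)$ such that the coordinates of $c(\mu)$ have bounded degree.
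\end{itemize}
Then the threefolds over $\PP^1$ with generic fiber $(\mu^*\cS)/G'$ and form $\omega\wedge ds$ are birationally bounded.
\end{lemma}

\begin{proof}
After stratifying, $\cM$ is affine and each of its coordinates satisfies a fixed monic equation whose coefficients are rational functions of $c$, defined on the stratum. Hence all coordinates of $\mu$ have bounded degree. The covers of $\PP^1$ in question lie in finitely many Hurwitz families. So the pairs $(L,\mu)$ are parametrized by a scheme of finite type. Form the pullback and the quotient over this scheme.
\end{proof}

\subsection{Conics}\label{sec:conic}
Suppose that a threefold is birationally a conic over the function field $k$ of a surface. Suppose also that, on this conic, its volume form has a simple pole at a closed point with residue field $k(\sqrt r)\neq k$, and no other zeros or poles. Then the threefold and its form can be written as
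\begin{equation}\label{eq:conic}
x^2-ry^2=f,\qquad \Omega=\frac{dy}{x}\wedge\omega_0=\dlog(x+\sqrt r\,y)\wedge\frac{\omega_0}{\sqrt r},
\end{equation}
where $f\in k^\times$ and $\omega_0$ is a rational $2$-form on the surface. Multiplying $f$ by a norm from $k(\sqrt r)$ does not change the birational class. This class is therefore determined by $k$, the residue $\omega_0/\sqrt r$ and the Brauer class $\beta=(r,f)$.

\subsection{Smooth models}
\begin{lemma}\label{lem:model}
Let $\cH$ be a linear system on $Y$ without fixed components. After a modification, the strict transform of $\cH$ has the following properties.
\begin{enumerate}
\item It has no base points on the double curves of $D$.
\item Its base locus contains no smooth rational curve lying in $D$.
\item It is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
The order of the base ideal is a piecewise linear function on the cone complex of monomial valuations of $(Y,D)$. After blowing up strata, it is linear on each cone \cite{DP}. Then no triple point is a base point of the strict transform, so each double curve contains only finitely many base points. Blowing up one of them lowers the degree of the fixed part of $\cH$ restricted to that curve. After finitely many steps we obtain (1).

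A smooth rational base curve in $D_v$ is now disjoint from $\partial D_v$. Blowing it up does not change $D_v$, and strictly decreases the fixed part of $\cH|_{D_v}$. After finitely many steps we obtain (2).

Let $H\in\cH$ be general. It contains no stratum, so $(Y,D+\epsilon H)$ is dlt for small $\epsilon>0$, and $K_Y+D+\epsilon H\equiv\epsilon H$. If $H$ is not nef, there is thus an $H$-negative extremal contraction $g$. The curves it contracts lie in the base locus, so $g$ is small. They are smooth and rational because $R^1g_*\cO_Y=0$. By (2), such a curve $C$ is not contained in $D$, so $K_Y\cdot C\le0$. A smooth threefold has no small $K$-negative extremal contraction \cite[Theorem 3.3]{Mori}. Hence $K_Y\cdot C=0$ and $C\cap D=\emptyset$.

The flop of $g$ is an isomorphism near $D$, so it preserves (1) and (2). A sequence of such flops terminates \cite[Section 6.2]{KM}, and we obtain (3).
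\end{proof}

\begin{corollary}\label{cor:morphism}
Let $Y\dashrightarrow X$ be a birational contraction onto a normal projective variety, and let $X\to B$ be a morphism to a projective variety. After a modification, $Y\dashrightarrow B$ is a morphism.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:model} to the transform of a very ample system on $B$. The map $Y\dashrightarrow X$ is still a birational contraction. On a common resolution $p\colon W\to Y$, $q\colon W\to X$, write $p^*H=q^*H_X+F$, where $H_X$ is pulled back from $B$. The divisor $F$ is effective and $p$-exceptional, hence $q$-exceptional. It is also $q$-nef. By the negativity lemma $F=0$, so $\cH$ is free.
\end{proof}

\section{Pencils of rational surfaces}

In this section, $\pi\colon Y\to\PP^1$ is a morphism with connected fibers. We assume that its generic fiber has a birational $K$-morphism $Y_K\to S$, where $S$ is a del Pezzo surface of Picard rank one over $K$ or a Hirzebruch surface $\mathbb F_m$ over $K$. Write $\Omega=\omega\wedge ds$, and let $E\subset S$ be the polar curve of $\omega$. A bar denotes base change to $\bar K$. There are two cases.
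\begin{itemize}
\item In the \emph{singular case}, $\bar E$ is a nodal rational curve or a cycle of rational curves, and $\bar D=D_{\bar K}$ is a cycle. The iterated residues of $\omega$ at the nodes are $\pm\eta$, with $\eta^2\in K$.
\item In the \emph{smooth case}, $E\cong D_K$ is a smooth curve of genus one.
\end{itemize}

\subsection{Bad fibers}
\begin{lemma}\label{lem:bad}
For a suitable coordinate $s$, there is a set $\Sigma\subset\PP^1$ of at most $13$ points such that all vertical components of $D$ lie over $\Sigma$, and the following holds.
\begin{enumerate}
\item In the singular case, $\eta^2$ has bounded degree. Over $\PP^1\setminus\Sigma$ the double curves of $D$ are \'etale and pairwise disjoint, and inertia acts trivially on the dual graph of $\bar D$.
\item In the smooth case, the Jacobian of $E$ has a minimal equation $y^2=x^3+a_4x+a_6$ with $a_i\in\CC[s]$ and $\deg a_i\le i$, in which the residue of $\omega$ corresponds to $dx/y$. Moreover $\infty\in\Sigma$, and $E$ has good reduction outside $\Sigma$.
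\end{enumerate}
\end{lemma}

\begin{proof}
(1) The residue of $\Omega$ on a horizontal double curve is $\pm\eta\,ds$. It has simple poles at the triple points, and no other zeros or poles. Consider a point of this curve with ramification index $e$ over $b\in\PP^1$. Then
\[
e\bigl(\ord_b(\eta^2ds^2)+2\bigr)=
\begin{cases}0&\text{at a triple point,}\\ 2&\text{otherwise.}\end{cases}
\]
Thus the quadratic differential $\eta^2ds^2$ has no zeros, and so has at most four poles. Let $\Sigma$ be the set of poles.

Over $b\notin\Sigma$ we have $e=1$, and the horizontal double curves contain no triple points. Hence inertia at $b$ fixes the nodes of $\bar D$. It also fixes their branches, which lie on different components of $D$. Finally, suppose that $D$ has a component over $b$. Since $D$ is connected, some horizontal $D_v$ contains a vertical double curve over $b$. Since $\partial D_v$ is connected, a horizontal double curve then has a triple point over $b$, a contradiction.

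(2) The horizontal part of $D$ is a single rational surface $D_v$ with a genus one fibration. Its boundary $\partial D_v$ is connected and vertical. Choose $s$ so that it lies over $\infty$. Since $D$ is connected, so do all vertical components.

A relatively minimal rational genus one surface has at most one multiple fiber, and such a fiber supports the only anticanonical divisor. So there is no multiple fiber over $\mathbb A^1$. There the relatively minimal model of $D_v$ is \'etale locally isomorphic to its Jacobian, which is a rational elliptic surface. Both the residue of $\Omega$ and $dx/y\wedge ds$ generate the canonical sheaf over $\mathbb A^1$, so their ratio is constant. Rescale the equation to make it $1$. Let $\Sigma$ consist of $\infty$ and the zeros of the discriminant.
\end{proof}

\begin{lemma}\label{lem:conductor}
The Galois action on $\Pic(\bar S)$ is ramified at no more than $b_3(Y)+16$ points.
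\end{lemma}

\begin{proof}
The space $V=K_S^\perp\subset\Pic(\bar S)_\QQ$ has dimension at most $8$. It defines a direct summand of $R^2\pi_*\QQ$ over an open set $j\colon U\hookrightarrow\PP^1$. By the decomposition theorem \cite{BBD}, $H^1(\PP^1,j_*V)$ is a summand of $H^3(Y,\QQ)$. Computing the Euler characteristic gives
\[
h^1(\PP^1,j_*V)\ \ge\ \sum_b\operatorname{codim}V^{I_b}-2\dim V,
\]
where $I_b$ is the inertia group at $b$.
\end{proof}

Let $\Sigma'$ be the union of $\Sigma$ and these ramification points. Then $|\Sigma'|\le b_3(Y)+29$.

\subsection{The degree of the period point}
In this subsection $S$ is a del Pezzo surface of Picard rank one. Let $E^\perp\subset\Pic(\bar S)$ be the lattice orthogonal to all components of $\bar E$. A \emph{root} is a class $\alpha\in E^\perp$ with $\alpha^2=-2$. Its \emph{period} is
\[
\phi(\alpha)=\alpha|_{\bar E}\in\Pic^0(\bar E)=\Pic^0(\bar D).
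\]
In the singular case we orient the cycle and view $\phi(\alpha)$ as an element of $\bar K^\times$, as in \cite{GHK2}. In the smooth case we write $x(\alpha)$ for its $x$-coordinate in the equation of Lemma~\ref{lem:bad}. These elements lie in an extension of $K$ of bounded degree.

We also write $\alpha$ for the pullback to $Y_{\bar K}$. Since $S$ has Picard rank one,
\begin{equation}\label{eq:orth}
H\cdot\alpha=0\qquad\text{for every }H\in\Pic(Y).
\end{equation}
Hence neither $\alpha$ nor $-\alpha$ is effective. By Serre duality and Riemann--Roch, all cohomology groups of $\pm\alpha$ and $\pm\alpha-\bar D$ vanish. So those of $\alpha|_{\bar D}$ vanish too, and $\phi(\alpha)$ is not trivial.

We will measure how close to trivial it can be. For the next two lemmas, let $R=\CC[[\sigma]]$ be a finite extension of a completed local ring of $\PP^1$, such that $\alpha$ is defined over $\CC((\sigma))$. Let $\cY$ be a regular, flat, projective model of $Y_K$ over $R$. Denote by $\cY_0$ its special fiber and by $\cD$ the closure of $D_K$. We assume that $\cY$ has an ample line bundle $H$ with $H\cdot\alpha=0$.

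The first lemma is an analogue for surfaces of the balanced extensions of line bundles on curves \cite{Cap}.

\begin{lemma}\label{lem:balanced}
The class $\alpha$ extends to a line bundle $\cL$ on $\cY$ with $H^1(\cY,\cL)=H^1(\cY,\cL^{-1})=0$.
\end{lemma}

\begin{proof}
Choose any extension $\cL$, and consider the function
\[
Z\longmapsto-2H\cdot\cL\cdot Z-H\cdot Z^2
\]
on divisors supported on $\cY_0$. It is invariant under adding $\cY_0$, because $H\cdot\alpha=0$. By Zariski's lemma, its quadratic part is positive definite modulo $\QQ\cY_0$. So it attains a minimum. After twisting $\cL$ by a minimizer, we have
\begin{equation}\label{eq:balanced}
2\,|H\cdot\cL\cdot Z|\le-H\cdot Z^2\qquad\text{for all vertical }Z.
\end{equation}

Suppose that $u$ is a nonzero section of $\cL|_{\cY_0}$. Let $Z'$ be the largest subdivisor of $\cY_0$ on which $u$ vanishes, and set $Z=\cY_0-Z'\neq0$. Then $u$ is a section of $\cL(-Z')|_Z$ which does not vanish identically on any irreducible component of $Z$. Therefore
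\[
H\cdot\cL\cdot Z\ \ge\ H\cdot Z'\cdot Z=-H\cdot Z^2 .
\]
With \eqref{eq:balanced}, this forces $H\cdot Z^2=0$ and equality above. So $Z$ and $Z'$ are rational multiples of $\cY_0$, and $u$ trivializes $\cL(-Z')$ on every component of $\cY_0$. Then $\alpha^2=\cL^2\cdot\cY_0=0$, which is false.

Thus $H^0(\cY_0,\cL)=0$, so $H^1(\cY,\cL)$ has no torsion. It vanishes on the generic fiber, hence it is zero. The same argument applies to $\cL^{-1}$.
\end{proof}

\begin{lemma}\label{lem:exponent}
Suppose that $K_{\cY/R}+\cD\sim G$ with $0\le G\le m\cY_0$. Suppose that $\phi(\alpha)$ extends to a line bundle $\cN$ on $\cD$ which is trivial modulo $\sigma^k$. Then $k\le m$.
\end{lemma}

\begin{proof}
Take $\cL$ as in Lemma~\ref{lem:balanced}. Multiplication by $\sigma^m$ on $\cL^{-1}(G)$ factors through $\cL^{-1}$, so it kills $H^1(\cY,\cL^{-1}(G))$. By duality, it kills the torsion module $H^2(\cY,\cL(-\cD))$. Since $H^1(\cY,\cL)=0$, it also kills $H^1(\cD,\cL)$.

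We may assume $k>0$. The line bundle $\cL|_{\cD}\otimes\cN^{-1}$ is trivial on the generic fiber, so it has a section which is not divisible by $\sigma$. Modulo $\sigma^k$, this gives a section of $\cL|_{\cD}/\sigma^k$ which is not killed by $\sigma^{k-1}$. Since $H^0(\cD,\cL)=0$, the group $H^0(\cD,\cL/\sigma^k)$ embeds in $H^1(\cD,\cL)$. Hence $k\le m$.
\end{proof}

Let $v$ be a valuation of $\bar K$ over $b\in\PP^1$, with value $1$ on a local parameter at $b$. Define the \emph{order of contact} of the period with the identity as
\[
\kappa_v(\alpha)=\max\{0,\,v(\phi(\alpha)-1)\}\qquad\text{or}\qquad\kappa_v(\alpha)=\max\{0,\,-\tfrac12v(x(\alpha))\},
\]
in the singular and the smooth case respectively. At $b=\infty$ we use $x/s^2$ in place of $x$.

\begin{proposition}\label{prop:height}
We have $\kappa_v(\alpha)=0$ if $b\notin\Sigma'$, and $\kappa_v(\alpha)\le4$ for every $b$. Consequently $\phi(\alpha)$, respectively $x(\alpha)$, has bounded degree.
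\end{proposition}

\begin{proof}
We first describe two situations in which the bundle $\cN$ of Lemma~\ref{lem:exponent} exists. Let $e=1/v(\sigma)$, and assume that $k=e\,\kappa_v(\alpha)$ is positive.
\begin{enumerate}
\item[(a)] In the singular case, suppose that $\cD$ has normal crossings and that its double curves are disjoint sections over $R$. Reglue the trivial bundle along one of them by the unit $\phi(\alpha)^{\pm1}$. This unit is $1$ modulo $\sigma^k$, so the resulting bundle is trivial modulo $\sigma^k$.
\item[(b)] In the smooth case, suppose that $\cD$ is regular and has a section. Then $\Pic^0_{\cD/R}$ is the identity component of the N\'eron model \cite[Theorem 9.5/4]{BLR}, that is, the smooth locus of a minimal Weierstrass model over $R$. Passing to a minimal equation can only lower a negative valuation of $x$. So $\phi(\alpha)$ is an $R$-point of $\Pic^0_{\cD/R}$ which is trivial modulo $\sigma^k$.
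\end{enumerate}

Suppose that $b\notin\Sigma'$. Let $R$ be the completed local ring at $b$, and take $\cY=Y_R$. The class $\alpha$ is defined over the fraction field of $R$, and \eqref{eq:orth} provides $H$. By Lemma~\ref{lem:bad}, we have $K_{\cY/R}+\cD\sim0$, and (a) or (b) applies. Lemma~\ref{lem:exponent} with $m=0$ gives $\kappa_v(\alpha)=0$.

Now let $b$ be arbitrary, with local parameter $t$. Let $T$ be the union of the components of $\pi^{-1}(b)$ which are not contained in $D$. Take an embedded resolution $\tilde Y\to Y$ of $T$ with boundary $D$ \cite[Theorem 1.4]{CJS}. Its centers are smooth, lie in the successive strict transforms of $T$, and have normal crossings with $D$ and the exceptional divisors. On $\tilde Y$, the total transform of $D\cup\pi^{-1}(b)$ has simple normal crossings. We claim that every exceptional divisor $F$ satisfies
\[
\ord_F\Omega\le2\ord_Ft .
\]
Indeed, let $F_i$ be the earlier exceptional divisors containing the center of $F$. Since $\Omega$ has no zeros on $Y$, and the center has codimension at most three and lies in the strict transform of $T$, we have
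\[
\ord_F\Omega\le2+\sum_i\ord_{F_i}\Omega,\qquad \ord_Ft\ge1+\sum_i\ord_{F_i}t .
\]
The claim follows by induction. Hence
\begin{equation}\label{eq:disc}
0\le A(F)\le3\ord_Ft
\end{equation}
for every component $F$ of the total transform of $D\cup\pi^{-1}(b)$ which meets the fiber over $b$.

Make a base change $t=\sigma^e$ after which $\alpha$ is defined, as are the nodes of $\bar D$ in the singular case, or a point of $E$ in the smooth case. Normalize, and take a projective toroidal resolution $\cY$ which does not change the generic fiber \cite{KKMS}. Then $\cD+(\cY_0)_{\mathrm{red}}$ has simple normal crossings, so (a) or (b) applies. There is an ample bundle on $\cY$ which differs from a pullback from $Y$ by a vertical divisor, so it is orthogonal to $\alpha$.

On toroidal valuations, $A$ and $\ord t$ are linear on each cone. Thus \eqref{eq:disc} holds for every component $F$ of $\cY_0$. The section $\Omega/\dlog\sigma$ of $K_{\cY/R}+\cD$ has divisor
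\[
G=\sum_F\bigl(A(F)-1+\ord_F\sigma\bigr)F,\qquad\text{so}\qquad0\le G\le(3e+1)\cY_0 .
\]
Lemma~\ref{lem:exponent} gives $e\,\kappa_v(\alpha)\le3e+1$, hence $\kappa_v(\alpha)\le4$.

For the last assertion, count the zeros of $\phi(\alpha)-1$ or the poles of $x(\alpha)$.
\end{proof}

\subsection{Recovering the threefold}
We return to the general $S$ of this section. By Tsen's theorem, $K$ has trivial Brauer group. In particular, geometrically rational curves over $K$ have infinitely many $K$-points.

\begin{lemma}\label{lem:list}
After replacing $\mathbb F_1$ by $\PP^2$, one of the following holds.
\begin{enumerate}
\item $(S,\omega)$ is birational to a $K$-torus with an invariant form.
\item $E$ is smooth, and there is a volume preserving birational map $(S,E)\dashrightarrow(\mathbb F_2,E)$.
\item $S$ is a quadric of Picard rank one, and $\bar E$ consists of two conjugate conics.
\item $S$ is a del Pezzo surface of Picard rank one, and the roots span $E^\perp_\QQ$. Either $E$ is smooth, or $K_S^2\le6$ and $\bar E$ is not a hexagon.
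\end{enumerate}
\end{lemma}

\begin{proof}
A del Pezzo surface of Picard rank one is $\PP^2$, is a quadric, or has degree at most $6$. In each case, classes of square $-2$ span $K_S^\perp\otimes\QQ$. This gives (4) when $E$ is smooth. If $E$ is smooth and $S=\mathbb F_m$, then $m\le2$, and $E$ is a double cover $p\colon E\to\PP^1_K$. By Section~\ref{sec:conic} with $\beta=0$, we may replace $S$ by $\PP(p_*\cO_E)=\mathbb F_2$. This gives (2). Assume from now on that $E$ is singular.

\emph{Two sections.} Suppose that $S=\mathbb F_m$ and that the horizontal part of $\bar E$ consists of two sections. Then $S$ is birational to $T_1\times\PP^1$, where $T_1$ is a one-dimensional $K$-torus, and $\omega$ becomes the product of an invariant form on $T_1$ and a form $\theta$ on $\PP^1$. Taking the residue along a section shows that $\theta$ has exactly two poles, both simple. Their complement is again a torus, so (1) holds. This covers $m\ge3$, and $m=2$ when $E$ contains the negative section.

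\emph{The plane.} If $\bar E\subset\PP^2$ is a triangle, then (1) holds. Otherwise $E$ is a nodal cubic, or a conic and a line. Blow up the node, respectively a general $K$-point of the conic. This reduces us to the case of two sections.

\emph{Quadrics.} Suppose that $S$ is a quadric, or the resolution of a quadric cone whose vertex is not on $E$. If $E$ has a $K$-point, projection from it reduces us to the plane. If not, no component of $\bar E$ is defined over $K$, so $\bar E$ consists of four lines or of two conics. Four lines give (1). Two conics give (3) if $S$ has Picard rank one, and are two sections otherwise.

\emph{Degree $d\le6$.} The class $K_S$ is primitive and generates the invariant Picard group. So the Galois group permutes the $k$ components of $\bar E$ transitively, and $k$ divides $d$. The case $(d,k)=(6,6)$ is toric. For $k=1$ we have $E^\perp=K_S^\perp$. For
\[
(d,k)=(4,2),\ (5,5),\ (6,2),\ (6,3),
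\]
the lattice $E^\perp$ is $D_4$, $0$, $A_2$, $A_1$ respectively. The remaining cases are $(2,2)$, $(3,3)$ and $(4,4)$. Contracting lines in $\bar E$ does not change $E^\perp$, and reduces them to $(3,1)$, $(4,2)$ and $(6,2)$. So (4) holds.
\end{proof}

\begin{theorem}\label{thm:pencil}
The pairs $(Y,\Omega)$ considered in this section are birationally bounded.
\end{theorem}

\begin{proof}
We go through the cases of Lemma~\ref{lem:list}.

\textbf{Case (1).} The rays in the cocharacter lattice of the torus correspond to the divisors of log discrepancy zero for $\omega$. These are monomial valuations at the nodes of $\bar D$. By Lemma~\ref{lem:bad}, the splitting field of the torus is therefore unramified outside $\Sigma$. Apply Lemma~\ref{lem:descent} to the family
\[
(\mathbb G_m^2,\ \eta\,\dlog z_1\wedge\dlog z_2),\qquad\eta\in\mathbb G_m,
\]
with $c=\eta^2$. Here $G$ runs through the finitely many conjugacy classes of finite subgroups of $\mathrm{GL}_2(\ZZ)$, acting on $\eta$ by the determinant.

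\textbf{Cases (2) and (4).} In case (2), replace $S$ by $\mathbb F_2$. Let $d=K_S^2$. If $E$ is singular, let $P$ be the set of nodes of $\bar E$. If $E$ is smooth, let $P$ be the set of points $p\in\bar E$ with $dp\sim-K_S|_{\bar E}$. A \emph{marking} consists of an ordering of $P$ and a geometric basis of $\Pic(\bar S)$. The latter means a basis given by an ordered blowdown to $\PP^2$, by the ordered rulings of a quadric, or by the fiber and the negative section of $\mathbb F_2$. A finite group $G$, the product of a Weyl group and a symmetric group, acts simply transitively on the markings.

A marked triple $(\bar S,\bar E,\omega)$ has no nontrivial automorphisms. Indeed, an automorphism comes from a projective transformation of $\PP^2$, or of $\PP^3$ if $d=8$. If $E$ is smooth, it fixes a point of $\bar E$ and a nonzero differential, hence it fixes $\bar E$ pointwise. If $E$ is singular, it fixes four points of $\PP^2$ in general position. For $d=6$ the fourth point is a node of $\bar E$; this lies on no line of $\bar S$, since each line meets $\bar E$ once and is not a component.

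So marked triples of each discrete type are parametrized by an algebraic space $\cM$ of finite type, with a $G$-equivariant universal family. Define $c\colon\cM\to\mathbb A^m$ as follows.
\begin{itemize}
\item In the singular case, its coordinates are $\eta^2$ and $\phi(\alpha)+\phi(\alpha)^{-1}$, for all roots $\alpha$.
\item In the smooth case, they are $a_4$ and $a_6$, together with the $x(\alpha)$ in case (4). The Weierstrass equation is normalized by the residue of $\omega$.
\end{itemize}
The map $c$ is quasi-finite. In the singular case, the periods of the roots determine $\phi$ on $E^\perp$ up to finitely many choices, and $\phi$ determines the pair by the Torelli theorem \cite[Theorem 1.8]{GHK2}. In the smooth case, $c$ determines the restriction $\Pic(\bar S)\to\Pic(\bar E)$ up to translation and finitely many choices. This restriction gives the embedding of $\bar E$ in the plane or quadric, and the points to be blown up. In both cases the residue fixes $\omega$ up to finitely many choices.

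By Lemma~\ref{lem:bad} and the definition of $\Sigma'$, the field of definition of a marking of $S$ is unramified outside $\Sigma'$. By Lemma~\ref{lem:bad} and Proposition~\ref{prop:height}, the coordinates of $c$ have bounded degree. Now apply Lemma~\ref{lem:descent}.

\textbf{Case (3).} The planes of the two conics meet in the line through the two nodes. Decomposing the quadratic form of $S$ along this line, we can write
\[
S\colon\ x^2-r_1y^2=Q(z,w),\qquad E\colon\ z^2=r_2w^2 .
\]
Here $r_1$ and $r_2$ are squarefree polynomials with roots in $\Sigma$. By Tsen's theorem, every element of $K^\times$ is a value of $x^2-r_1y^2$, so we are free to rescale $Q$. Put $\zeta=z+\sqrt{r_2}\,w$ and let a prime denote conjugation. Then
\[
Q=\mu\zeta^2+a\,\zeta\zeta'+\mu'\zeta'^2,\qquad a\in K,\quad\mu\in K(\sqrt{r_2})^\times .
\]
Rescale $Q$ so that $a^2-4\mu\mu'$ is a squarefree polynomial. Its roots lie in $\Sigma'$, since inertia elsewhere fixes both conics and each of the four lines of $\bar S$ through the nodes.

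Let $\alpha$ be the difference of the rulings. Its period is the ratio of the two roots of $Q$ in the coordinate $\zeta/\zeta'$. Hence
\[
\frac{a^2-4\mu\mu'}{\mu\mu'}=\phi(\alpha)+\phi(\alpha)^{-1}-2 .
\]
By Proposition~\ref{prop:height}, both $\mu\mu'$ and $a$ have bounded degree.

Substituting $\nu\zeta$ for $\zeta$ and dividing $Q$ by $\nu\nu'$ replaces $\mu$ by $\mu\nu/\nu'$. By Hilbert's Theorem 90, we may thus replace $\mu$ by any element of the same norm. The proof of Tsen's theorem provides one of bounded degree. Then $S$ and $E$ have equations of bounded degree. They determine $\omega$ up to sign together with $\eta^2$, so $\omega$ is bounded as well.
\end{proof}

\section{Conic bundles}

In this section, $\pi\colon Y\to B$ is a morphism onto a normal projective surface, with general fiber $\PP^1$. The horizontal part of $D$ has degree two over $B$. In particular $B$ is rational.

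If the horizontal part has two components, let $D_v$ be one of them, with residue $\omega$. Then $(Y,\Omega)$ is birational to $(\PP^1\times D_v,\ \dlog z\wedge\omega)$, which has a toric model by \cite[Proposition 1.3]{GHK1}. So we assume that the horizontal part is an irreducible surface $D_h$. We use the notation of \eqref{eq:conic}, and write $\omega=\omega_0/\sqrt r$ for the residue of $\Omega$ on $D_h$.

\subsection{The base and the discriminant}
On any model of $B$, put $\Gamma=-\frac12\dv(\omega^{\otimes2})$, so that $2(K_B+\Gamma)\sim0$. Let $C$ be a curve with coefficient $c$ in $\Gamma$. The extension $\CC(D_h)/\CC(B)$ is ramified along $C$ exactly when $c\notin\ZZ$. A divisor of $\CC(D_h)$ above $C$ therefore has log discrepancy
\begin{equation}\label{eq:cover}
1-c\quad\text{if }c\in\ZZ,\qquad 2(1-c)\quad\text{otherwise.}
\end{equation}
Hence $c\le1$ on every model. On $B$ itself $c\in\{0,\frac12,1\}$, because every curve on $B$ is dominated by a curve on $D_h$.

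On a smooth model, let $\Delta$ be the ramification curve of $\beta$. The residue of $\beta$ gives a nontrivial double cover of each component of $\Delta$, which is unramified at the smooth points of $\Delta$ \cite{AM}. We call $\Delta$ \emph{standard} if its singular points are nodes, and at each node the cover is ramified on both branches. This holds on a sufficiently high model, and persists under further blowups \cite{Sar}. We need it on a model where $\Gamma$ is still effective.

\begin{proposition}\label{prop:standard}
After modifying $Y$ and replacing $B$ by a higher model, $\pi$ is a morphism to a smooth surface on which $\Gamma$ is effective and $\Delta$ is standard.
\end{proposition}

\begin{proof}
Choose a resolution $B^\sharp\to B$ on which $\Supp\Gamma\cup\Delta$ has simple normal crossings, $\Delta$ is standard, and the components of $\Gamma$ with coefficient $\frac12$ are disjoint. Among the smooth intermediate models on which $\Gamma$ is effective, let $\hat B$ be maximal. The minimal resolution of $B$ is one such model.

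Blowing up a point with $\operatorname{mult}\Gamma\ge1$ keeps $\Gamma$ effective. So $B^\sharp\to\hat B$ is an isomorphism over every such point. It follows that $\Delta$ is standard along $\lfloor\Gamma\rfloor$. It also follows that on $B^\circ=\hat B\setminus\lfloor\Gamma\rfloor$, the divisor $\Gamma$ is one half of a smooth curve. In particular, every divisor lying over a point of $B^\circ$ has coefficient $c<0$.

\textbf{Step 1: the map to $\hat B$ is a morphism.} Apply Lemma~\ref{lem:model} to the transform $\cH$ of a very ample system on $\hat B$. Its base locus lies over finitely many points of $B$. So the flops take place over $B$, and $Y\to B$ remains a morphism.

We claim that every exceptional curve $C$ of $\hat B\to B$ is dominated by a divisor on $Y$. By \eqref{eq:cover}, a divisor of $\CC(D_h)$ above $C$ has log discrepancy at most $1$. Its center on $D_h$ is thus a curve or a point of $\partial D_h$. The second possibility is excluded, because $Y\dashrightarrow\hat B$ is a morphism near $\partial D_h$. So the center is a curve $C'$. It is contracted by the generically finite morphism $D_h\to B$, hence $C'^2<0$.

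If $C'$ were a base curve of $\cH$, it would be disjoint from $\partial D_h$. By adjunction it would be a smooth rational curve, contrary to Lemma~\ref{lem:model}(2). Thus $Y\dashrightarrow\hat B$ is a morphism at the generic point of $C'$. The preimage of the Cartier divisor $C$ has a component through $C'$, which proves the claim.

Take a resolution $p\colon W\to Y$ with a morphism $q\colon W\to\hat B$, and write $p^*H=q^*H_0+F$. The divisor $F$ is effective, $p$-exceptional, vertical over $\hat B$, and $q$-nef. By the claim, over each curve of $\hat B$ there is a divisor not contained in $F$. Shokurov's negativity lemma \cite[Lemma 3.3]{Bir} says that such an $F$ is zero. So $Y\to\hat B$ is a morphism.

\textbf{Step 2: the fibers over $B^\circ$ are curves.} Let $F\subset Y$ be a vertical prime divisor. The restriction of $\ord_F$ to $\CC(B)$ is $m\ord_C$ for some $m\ge1$ and some divisor $C$ over $\hat B$, with coefficient $c$. Choose a uniformizer $u$ and a general unit $w$ for $\ord_C$. By \eqref{eq:conic}, on a finite cover,
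\[
\Omega=(\text{unit})\cdot u^{1-c}\,\dlog(x+\sqrt r\,y)\wedge\dlog u\wedge\dlog w .
\]
A wedge product of logarithmic differentials has at most simple poles, so $A(F)\ge m(1-c)$. As $A(F)\le1$, we get $c\ge0$. Hence $F$ does not map to a point of $B^\circ$.

\textbf{Step 3: $\Delta$ is standard on $B^\circ$.} Run the minimal model program for $Y$ over $B^\circ$. By Step 2 and Mori's classification \cite[Theorems 3.3 and 3.5]{Mori}, each birational step is the blowup of a smooth curve in a smooth threefold. The program ends with a conic bundle over $B^\circ$ with smooth total space and relative Picard rank one. The discriminant of such a conic bundle is the ramification curve of $\beta$, and it is standard \cite[Chapitre I]{Beau}.
\end{proof}

From now on $B$ is as in Proposition~\ref{prop:standard}.

\begin{lemma}\label{lem:genus}
Every component $\Delta_i$ of $\Delta$ satisfies $(K_B+\Delta)\cdot\Delta_i\ge0$. Moreover,
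\[
(K_B+\Delta)\cdot\Delta\le b_3(Y).
\]
\end{lemma}

\begin{proof}
Let $\Delta_i^\nu$ be the normalization, of genus $g_i$, and let $n_i$ be the number of its points lying over nodes of $\Delta$. The residue of $\beta$ is a nontrivial local system $L_i$ of rank one, ramified exactly at these points. Hence
\[
(K_B+\Delta)\cdot\Delta_i=2g_i-2+n_i=h^1(\Delta_i^\nu,j_*L_i).
\]
Over the generic point of $\Delta_i$, the threefold $Y$ is a blowup of a conic bundle whose fiber is a pair of conjugate lines. So $L_i$ occurs in $R^2\pi_*\QQ$ along $\Delta_i$. By the decomposition theorem, $\bigoplus_iH^1(\Delta_i^\nu,j_*L_i)$ is a summand of $H^3(Y,\QQ)$.
\end{proof}

\subsection{Minimal models of the base}
We now run the minimal model program for $2K_B+\Delta$, as is usual in the theory of conic bundles and of orders on surfaces \cite{Sar,CI}. The effective divisor $\Gamma\equiv-K_B$ allows us to bound the outcome.

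\begin{lemma}\label{lem:dichotomy}
One of the following holds.
\begin{enumerate}
\item There is a morphism $B\to\PP^1$ whose general fiber $F$ is a smooth rational curve with $\Delta\cdot F\le3$.
\item There is a birational morphism $B\to B_0$ onto a normal projective surface, such that $B_0$ and the image of $\Delta\cup\Supp\Gamma$ lie in a bounded family.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=2K_B+\Delta$ and $N=K_B+\Delta$. Suppose that a curve $C$ spans an $M$-negative extremal ray. Then $K_B\cdot C<0$: this is clear if $C\not\subset\Delta$, and follows from $N\cdot C\ge0$ otherwise.

If $C$ is a $(-1)$-curve, then $\Delta\cdot C\le1$. So either $C$ meets $\Delta$ transversely in at most one point, or it is a component meeting the rest of $\Delta$ in two points. After contracting $C$, the curve $\Delta$ is still nodal, $\Gamma$ is still effective, and the inequalities of Lemma~\ref{lem:genus} still hold. Repeating, we reach a ruled surface with $\Delta\cdot F\le3$, or $\PP^2$ with $\deg\Delta\le5$, or a surface on which $M$ is nef. The first two outcomes give (1) and (2).

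Assume that $M$ is nef. Then $N=\frac12(M+\Delta)$ is nef by Lemma~\ref{lem:genus}. Since $N\equiv\Delta-\Gamma$ and $M\equiv N-\Gamma$, we have
\begin{equation}\label{eq:numbers}
N^2+N\cdot\Gamma=N\cdot\Delta\le n,\qquad M\cdot N+N\cdot\Gamma=N^2,\qquad M^2+M\cdot\Gamma=M\cdot N .
\end{equation}
All terms are nonnegative, so all are at most $n$.

\textbf{Case 1: $N^2>0$.} The Cartier divisor $H=M+N$ is nef and big, and so is $H-K_B=2N$. By effective base point freeness \cite{Kol93}, a fixed multiple of $H$ defines a birational morphism onto a normal surface $B_0$. By \eqref{eq:numbers}, the numbers $H^2$, $H\cdot\Gamma$ and $H\cdot\Delta=H\cdot N+H\cdot\Gamma$ are bounded. The nonzero coefficients of $\Gamma$ are at least $\frac12$, so (2) holds.

\textbf{Case 2: $N^2=0$.} Then $M\cdot N=M^2=0$. By the Hodge index theorem, $M$ and $N$ lie on one nef ray. Hence $-K_B\equiv N-M\equiv\Gamma$ is nef, $K_B^2=0$, and $\Delta\equiv-mK_B$ for some $m$.

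By Riemann--Roch, $|-K_B|$ is not empty. Changing $r$ by a square, we may therefore assume that $\omega_0$ has no zeros. Then $r=\omega_0^{\otimes2}/\omega^{\otimes2}$ is a ratio of two sections of $-2K_B$. It is not constant, since it is not a square. So $|-2K_B|$ defines a genus one fibration, with fiber $-K_B$ or $-2K_B$, and $r$ is a function of degree at most two on its base.

The curve $\Delta$ is vertical for this fibration. Along all but at most four fibers, $r$ is a nonzero constant, so $\beta=(r,f)$ is unramified there. As $\Delta$ is reduced, we get $m\le8$. Finally, since $-K_B$ is nef, $B$ has a birational morphism to $\mathbb F_j$ with $j\le2$. There $\Delta$ and $\Gamma$ have bounded classes, so (2) holds.
\end{proof}

\begin{theorem}\label{thm:conic}
The pairs $(Y,\Omega)$ considered in this section are birationally bounded.
\end{theorem}

\begin{proof}
In case (1) of Lemma~\ref{lem:dichotomy}, consider the composite $Y\to B\to\PP^1$. Its generic fiber contracts to a conic bundle over $\PP^1_K$ of degree $8-\Delta\cdot F\ge5$, and then to a $K$-minimal surface $S$ of degree at least $5$. By Iskovskikh \cite{Isk}, such an $S$ is a del Pezzo surface of Picard rank one or a conic bundle without singular fibers. The latter is a Hirzebruch surface, since $K$ has trivial Brauer group. So Theorem~\ref{thm:pencil} applies.

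In case (2), let $V$ be the complement of $\Delta\cup\Supp\Gamma$ in the smooth locus of $B_0$. The divisor $\Gamma$ determines $\omega^{\otimes2}$ up to a scalar. So $V$, the \'etale double cover $p\colon V'\to V$ defined by $\sqrt r$, and the form $\omega$ vary in a bounded family. By Section~\ref{sec:conic}, it remains to bound $f$ modulo norms.

The class $(r,f)$ is unramified on $V$. So every curve in $V$ along which $f$ has odd order splits in $V'$. Hence $\dv(f)=p_*C$ for some divisor $C$ on $V'$. Let $\iota$ be the covering involution. Then $C+\iota C$ is principal. Replacing $C$ by $C+\dv(g)+C_1-\iota C_1$ amounts to multiplying $f$ by the norm of $g$. So we may take $C$ from any set of representatives of the finite group
\[
H^1(\langle\iota\rangle,\Pic V').
\]
Then $f$ is determined up to a unit of $V$. Since squares are norms, this unit can be taken from a set of representatives of the finite group $\cO(V)^\times/\cO(V)^{\times2}$.

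The surface $V'$ is rational, being birational to $D_h$. After stratifying the parameter space and passing to a finite cover, the surfaces $V$ and $V'$ are complements of relative normal crossings divisors in smooth families of rational surfaces with constant Picard groups. The two finite groups are then constant, and their representatives can be chosen algebraically in the parameter. Thus $f$ can be chosen in a bounded family.
\end{proof}

\section{Boundedness of log Calabi--Yau threefolds}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $-K_Y$ is effective and nonzero, the $K_Y$-minimal model program gives a birational contraction $Y\dashrightarrow X$ onto a Mori fiber space $X\to B$.

If $B$ is a point, then $X$ is a $\QQ$-factorial terminal Fano threefold of Picard rank one. These are bounded by Kawamata's theorem \cite{Kaw}. The form $\Omega$ is the inverse of a section of $-K_X$, so $(X,\Omega)$ lies in a bounded family.

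Otherwise, by Corollary~\ref{cor:morphism}, we may assume that $Y\to B$ is a morphism, without changing $b_3(Y)$. If $B$ is a surface, we apply Theorem~\ref{thm:conic}. If $B$ is a curve, it is dominated by a component of $D$, so $B\cong\PP^1$. The generic fiber $X_K$ is a del Pezzo surface of Picard rank one. The inverse of $Y_K\dashrightarrow X_K$ contracts no curve, so this map is a morphism. We conclude by Theorem~\ref{thm:pencil}.
\end{proof}

\subsection{The bound on the Betti number is needed}
\begin{proposition}\label{prop:sharp}
If $b_3$ is not restricted, the threefolds underlying log Calabi--Yau pairs with maximal boundary are not birational to the fibers of any family of finite type.
\end{proposition}

\begin{proof}
Let $B=\PP^1\times\PP^1$ with coordinates $(s,t)$, and let $f$ be a general polynomial of bidegree $(2m,2m)$, with $m\ge4$. Consider the conic bundle
\[
\pi\colon Y_f=\{x^2-s(s-1)y^2=fz^2\}\longrightarrow B .
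\]
It has smooth total space and relative Picard rank one. The form $dy/x\wedge ds\wedge dt/t$, written in the chart $z=1$, has divisor $-D$, where
\[
D=\{z=0\}+\pi^*\bigl(\{s=\infty\}+\{t=0\}+\{t=\infty\}\bigr).
\]
This is a simple normal crossings divisor with triple points.

The discriminant $\Delta$ consists of the curve $C_f=\{f=0\}$ and two rulings, so $4K_B+\Delta$ is effective. By Sarkisov's theorem \cite{Sar}, the conic bundle structure on $Y_f$ is unique up to birational equivalence. The Brauer class ramifies along exactly one irrational curve, namely $C_f$. Thus the isomorphism class of $C_f$ is a birational invariant of $Y_f$.

Suppose that all $Y_f$ are birational to fibers of a family over a base $T$ of finite type. Fix $m$. The pairs $(f,\tau)$ such that $Y_f$ is birational to the fiber over $\tau\in T$ form a countable union of constructible sets. One of them dominates the space of polynomials $f$. On each of its fibers over $T$, the curve $C_f$ is constant up to isomorphism. So $\dim T$ is at least the number of moduli of $C_f$, which is $(2m+1)^2-7$. This is impossible for large $m$.
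\end{proof}

\subsection{Large complex structure limits}
In the Gross--Siebert approach to mirror symmetry \cite{GS}, one works with degenerations whose central fibers have toric components. Corollary~\ref{cor:main} says that the components of an arbitrary maximal Kulikov degeneration with Hodge--Tate limit are still drawn from a universal finite list of birational families.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $Y_i$ be the components of the central fiber, with double loci $D_i$. By adjunction, each $(Y_i,D_i)$ is a log Calabi--Yau pair, and one of them has maximal boundary. If $(Y_i,D_i)$ has maximal boundary, then every component of $D_i$ contains a zero-dimensional stratum. So every $Y_j$ meeting $Y_i$ has maximal boundary too. Since the central fiber is connected, all its components do.

In particular, the double surfaces and the triple curves are rational, and have no odd cohomology. The weight spectral sequence \cite{Ste} therefore gives
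\[
\mathrm{Gr}^W_3H^3_{\lim}\cong\bigoplus_iH^3(Y_i,\QQ).
\]
Hence $b_3(Y_i)\le n$ for all $i$, and Theorem~\ref{thm:main} applies. A Hodge--Tate structure has no odd weights, so in that case we may take $n=0$.
\end{proof}

\end{document}
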